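\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\FC}{\mathrm{FC}}
\newcommand{\Col}{\mathrm{Col}}
\newcommand{\rec}{\mathrm{rec}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{Doubly minimal subshifts over every countably infinite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A flow is doubly minimal if every pair of points taken from different orbits has a dense orbit in the square of the flow. We prove that every countably infinite group has a free, minimal, doubly minimal subshift. In our examples a pair fails to have a dense orbit only when its points differ by a group element with a finite conjugacy class, and this exception cannot be avoided. The main tool is a coding theorem: every nonempty shift of finite type over a finitely generated group contains a factor of a subshift on nine symbols whose nonblank symbols are as far apart as we wish.
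\end{abstract}

\maketitle

\section{Introduction}

Much of the structure of a minimal flow $X$ of a group $G$ can be read from the closed invariant subsets of $X\times X$. Every factor determines such a subset, and so does every automorphism. It is natural to look for flows that have as few of them as possible. The flow is called {\em doubly minimal} if $(x,y)$ has a dense orbit in $X\times X$ whenever $x\notin Gy$. We call it {\em strongly doubly minimal} if this is so whenever $x$ is not a translate of $y$ by a central element. These are topological versions of two-fold minimal self-joinings, and their study goes back to del Junco \cite{dJ}.

For $G=\Z$ the subject is well developed. King \cite{K} constructed the first infinite example, and used asymptotic pairs to show that the corresponding property for quadruples always fails. Weiss \cite{W} proved that every ergodic transformation of zero entropy has a doubly minimal model, and Huang and Ye \cite{HY} showed that doubly minimal systems are subshifts. Bitar, Donoso and Petite \cite{BDP} recently began the theory for general countable groups. They construct a strongly doubly minimal $\Z^d$-flow, show that strongly doubly minimal flows are expansive, and bound the possible order of topological minimal self-joinings for finitely generated abelian groups and Heisenberg groups. For large classes of groups, the closest existence results we know concern a weaker property. Frisch, Tamuz and Vahidi Ferdowsi \cite{FTV} showed that a countable group in which all nontrivial conjugacy classes are infinite (an ICC group) has a faithful minimal proximal flow. Glasner, Tsankov, Weiss and Zucker \cite{GTWZ} obtained a free one.

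Here we settle the existence problem for all countable groups: every countably infinite group has a free, minimal, doubly minimal subshift (Theorem \ref{main}). We also determine exactly which groups have a free strongly doubly minimal flow (Corollary \ref{strong}).

The main difficulty is visible in $\Z$. Suppose that $y$ agrees with $x$ on a left half-line and with a shift of $x$ on a right half-line. Then the orbit of $(x,y)$ accumulates on just two graphs. Pairs of this kind, which are related by a translation only piecewise, can occur as soon as $G$ has a nontrivial finite conjugacy class. To exclude them, a configuration must record the relative positions of its parts, and it must do so using ever sparser sets of sites. This is the purpose of Theorem \ref{sparse}. For amenable groups the obstacle is that a quasi-tiling leaves some sites uncovered. Their data can be moved into the tiles by the marriage theorem, as in \cite{DHZ}, but the matching may take too much room to describe. Downarowicz and Zhang \cite{DZ} encode tilings under the hypothesis that the group has the comparison property. We use the Lov\'asz Local Lemma to find a matching with a short description.

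Section \ref{background} fixes notation and states the results we quote. Section \ref{prelim} introduces the subshifts that approximate our example. The theorems and their consequences are stated in Section \ref{results}, and the theorems are proved in Section \ref{proofs}.

\section{Background}\label{background}

Throughout, $G$ is a countably infinite group. The elements with finite conjugacy class form a normal subgroup $\FC(G)$. The conventions that follow apply also to subgroups and quotients of $G$.

For a finite alphabet $\mathcal A$, the group acts on $\mathcal A^G$ by $(gx)(h)=x(hg)$. A {\em subshift} is a closed invariant set, and an {\em SFT} is a subshift defined by finitely many forbidden patterns. An {\em $F$-pattern} of a subshift is the restriction of one of its points to the finite set $F$. The pattern $p$ {\em occurs at $g$} in $x$ if $(gx)|_F=p$. A pair $(x,y)$ {\em shows} $(p,q)$ at $g$ if $p$ occurs at $g$ in $x$ and $q$ occurs at $g$ in $y$. A pair of points of a subshift $Y$ is {\em $F$-full} if it shows every pair of $F$-patterns of $Y$. We say that $y$ is obtained from $x$ by a {\em local rule} if $y(g)$ is a fixed function of the restriction of $gx$ to a fixed finite set, the {\em range} of the rule. A {\em code} is a map given by a local rule.

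A {\em window} is a finite symmetric set containing $1$. Finite subsets of groups are given arbitrary fixed orders, so that we can speak of the first point of $Kg$ with some property. For a window $K$, a set $M$ is {\em $K$-separated} if $m'\notin Km$ for distinct $m,m'\in M$, and it is {\em $K$-dense} if $KM=G$. A maximal $K$-separated set is $K$-dense. A finite coloring $\chi$ of $G$ is {\em $K$-proper} if $\chi(ag)\ne\chi(g)$ for all $g$ and all $a\in K\setminus\{1\}$. The $K$-proper colorings with $|K|$ colors form a nonempty SFT, $\Col(K)$.

A proper coloring turns greedy constructions into local rules. We treat the color classes one after another, and all sites of one class at the same time. For example, from a $K$-proper coloring we obtain by a local rule a point of $\Col(K)$, or a maximal $K$-separated set containing a given $K$-separated set.

We will use Hall's marriage theorem for locally finite graphs, Chernoff's inequality, and the following results.

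\begin{itemize}
\item A group is not a finite union of cosets of subgroups of infinite index (\cite{Ne}).
\item An amenable group has a F\o lner sequence of symmetric sets (\cite{Na}). A non-amenable group has a window $T$ such that $|TF|\ge2|F|$ for all finite $F$.
\item Suppose that each of countably many events depends on finitely many independent, finite-valued random variables, has probability at most $\pi$, and shares variables with at most $d$ of the other events. If $e\pi(d+1)\le1$, then some assignment of values avoids all the events. This is the Local Lemma (\cite{AS}) combined with compactness.
\item Let a countably infinite amenable group act freely on a zero-dimensional compact metrizable space. For every window $D$ and every $\epsilon>0$ there are finitely many clopen sets $O_j$ and finite sets $T_j\ni1$, with $|DT_j|\le(1+\epsilon)|T_j|$, such that the sets $tO_j$, $t\in T_j$, are pairwise disjoint and their union has measure greater than $1-\epsilon$ for every invariant probability measure (\cite[Theorem 3.13]{KS}; see also \cite{DH}). We call this the {\em quasi-tiling theorem}.
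\end{itemize}

\section{Definitions and preliminary results}\label{prelim}

An SFT may be too rigid to allow any cutting and pasting. We get around this by keeping two tracks and requiring only one of them to be correct near each site.

A {\em frame} is a quadruple $(K,V,Z,\rho)$ in which $K$ and $V$ are windows, $Z\subset\mathcal A^G$ is a nonempty SFT, and $\rho:\mathcal A\to\mathcal R$ is a non-constant map to a finite set. A {\em relay} for the frame is a triple $\omega=(z^0,z^1,i)$, consisting of two {\em tracks} $z^0,z^1\in\mathcal A^G$ and a {\em flag} $i:G\to\{0,1\}$, such that for each $g$ the track $z^{i(g)}$ agrees on $Vg$ with some point of $Z$. The relay is {\em settled} if $i$ is constant off a finite set.

Given a relay and a maximal $K$-separated set $M$, the associated {\em reading} is the configuration that is blank off $M$ and has the symbol
$$\bigl(i(m),\rho(z^0(m)),\rho(z^1(m))\bigr)$$
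at $m\in M$. The points of $M$ are the {\em markers} of the reading, and their symbols are {\em labels}. The {\em subshift of the frame} is the closure $Y$ of the set of readings of settled relays. By compactness, every point of $Y$ is a reading of some relay.

Note that $Y$ contains a point $e$ such that
\begin{equation}\label{special}
e(g)\ne e(1)\quad\text{for all } g\neq1.
\end{equation}
Indeed, take $1\in M$, $i\equiv0$ and $z^0\in Z$, and choose $z^1$ so that $\rho(z^1(1))$ differs from every other $\rho(z^1(g))$.

\begin{lemma}\label{insert}
Let $Y$ be the subshift of a frame $(K,V,Z,\rho)$. To each pattern $p$ of $Y$ we can assign a finite set $\hat p\ni1$, its {\em footprint}, with the following property. Suppose we are given a relay $(z^0,z^1,i)$, a $K$-proper coloring, and a family of pairs $(p_\alpha,g_\alpha)$ involving finitely many different patterns. Assume that the sets $\hat p_\alpha g_\alpha$ are pairwise disjoint and that $z^{i(g_\alpha)}$ agrees on $\hat p_\alpha g_\alpha$ with a point of $Z$. Then a local rule produces a reading in which $p_\alpha$ occurs at $g_\alpha$ for every $\alpha$. The range of the rule lies in the subgroup generated by $K$ and the footprints. If the relay is settled, the reading belongs to $Y$.
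\end{lemma}
\begin{proof}
Let $p$ be an $F$-pattern; we may assume that $1\in F$. It is the restriction of the reading of a settled relay $\omega_p$ along some set $M_p$. Say that the flag of $\omega_p$ is $0$ off a finite set $F_0\supset F$. Replace track $1$ off $VF_0$ by a point of $Z$, and change the flag to $1$ off $V^2F_0$. The result is again a relay. The same can be done with $0$ and $1$ exchanged. Thus there are a finite set $F_1\supset F$ and relays $\omega_{p,0},\omega_{p,1}$, both equal to $\omega_p$ on $F$, such that $\omega_{p,j}$ has flag $j$ off $F_1$. Let $\hat p:=V^5F_1\cup K^2F$.

We describe the insertion of $p$ at $g=1$. Let $a:=i(1)$ and $j:=1-a$. Copy from $\omega_{p,j}$ its track $a$ on $VF_1$, its flag on $V^2F_1$, and its track $j$ on $V^3F_1$. Set the flag equal to $a$ on $V^4F_1\setminus V^2F_1$. For $h\in V^2F_1$, the flagged track agrees on $Vh$ with that of $\omega_{p,j}$. For $h\in V^4F_1\setminus V^2F_1$, the set $Vh$ lies in $\hat p\setminus VF_1$, where track $a$ is unchanged and agrees with a point of $Z$. For all other $h$, neither the flag at $h$ nor the tracks on $Vh$ have changed. So we still have a relay. Since the footprints are disjoint, all the insertions can be made at once.

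The union of the sets $(M_{p_\alpha}\cap KF_\alpha)g_\alpha$, where $F_\alpha$ is the domain of $p_\alpha$, is $K$-separated. Extend it greedily to a maximal $K$-separated set. No point of $F_\alpha g_\alpha$ is added, since each is already a marker or is $K$-adjacent to one. The resulting reading contains the required patterns. On any finite set it agrees with the reading obtained from a finite subfamily, and finitely many insertions leave a settled relay settled. This proves the last assertion.
\end{proof}

Footprints may be enlarged at will. A {\em cluster} $P$ is a finite set of sites $a\in G$, each carrying a pattern $p_a$ of $Y$, such that the sets $\hat p_aa$ are pairwise disjoint. Their union is denoted by $\hat P$. To {\em place $P$ at $g$} is to insert each $p_a$ at $ag$. The next lemma is a finite relative of the separated covering property of \cite{GTWZ}, for which a probabilistic proof was given in \cite{B}.

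\begin{lemma}\label{clusters}
Let $Y$ be the subshift of a frame and let $W$ be a window. There are clusters $P$ and $B$ such that, for every $g\in\hat P^{-1}\hat P$ and all $W$-patterns $p,q$ of $Y$, some site $a$ of $P$ carries $q$ while $ag$ is a site of $B$ carrying $p$.
\end{lemma}
\begin{proof}
Let $w$ be the number of $W$-patterns, and let the window $D$ be a common footprint for them. Let $P$ consist of a $D^4$-separated set $A$ of $nw$ sites, with each pattern used $n$ times. The set $J:=\hat P^{-1}\hat P$ has at most $(nw|D|)^2$ elements.

Give each element of $G$, independently and uniformly, one of the $w$ patterns or a blank. Let $B$ consist of those $h\in AJ$ that receive a pattern while all other points of $D^2h$ are blank. This is a cluster. A given $h\in AJ$ is a site of $B$ carrying $p$ with probability $\theta:=(w+1)^{-|D^2|}$. For fixed $g$ the sets $D^2ag$, $a\in A$, are disjoint. Hence the conclusion fails with probability at most $|J|w^2(1-\theta)^n$, which is less than $1$ for large $n$.
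\end{proof}

We will display the position of a marker by placing copies of $B$ along a set that has small overlaps with its translates. The use of centralizers in the following proof is that of the switching elements of \cite{FTV}.

\begin{lemma}\label{generic}
Let $L$ be a window and let $E$ be the union of the finite conjugacy classes that meet $L$. There are $L^2E$-separated sets $C\subset G$ of every finite cardinality, avoiding any given finite set, such that $|C\cap LCk|\le2$ for all $k\notin E$.
\end{lemma}
\begin{proof}
Note that $E$ is a conjugation invariant window. Suppose that $C_n=\{c_1,\ldots,c_{n-1}\}$ has been chosen, and let $K_n:=C_n^{-1}LC_n$. Choose $c_n$ outside the given finite set, outside $L^2EC_n\cup LC_nK_n$, and so that $c_nkc_n^{-1}\notin L$ for all $k\in K_n\setminus\FC(G)$. This excludes only finitely many cosets of subgroups of infinite index, so a choice is possible.

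Suppose that $c_i\in Lc_jk$ for three pairs $(i,j)$ with distinct $i$. By separation the three $j$ are also distinct. Let $n$ be the largest index that appears. It appears in at most two of the pairs, and the remaining pair shows that $k\in K_n$. Since $K_n$ is symmetric and $c_n\notin LC_nK_n$, a pair that contains $n$ must be $(n,n)$. Then $c_nkc_n^{-1}\in L$. This forces $k\in\FC(G)$, and so $k\in E$.
\end{proof}

\section{Sparse codings and doubly minimal subshifts}\label{results}

Let $N$ be a finite normal subgroup of a group $H$. A {\em gauge} is a map $\zeta:H\to N$ such that $\zeta(nh)=n\zeta(h)$ for all $n\in N$ and $h\in H$. The gauges form an SFT, and each of them is injective on every coset of $N$.

\begin{theorem}\label{sparse}
Let $H$ be a finitely generated group, $N$ a finite normal subgroup, $K$ a window in $Q:=H/N$, and $Z$ a nonempty SFT over $H$. There is a nonempty $H$-subshift of triples $(z,\zeta,\beta)$, with $z\in Z$, $\zeta$ a gauge, and $\beta:Q\to\{0,\ldots,8\}$, such that:
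\begin{enumerate}
\item the set $\{\beta\ne0\}$ is $K$-separated;
\item two triples with the same $\beta$ differ by the action of an element of $N$.
\end{enumerate}
\end{theorem}

{\em Sketch of proof:} If $Q$ is not amenable, all the data can be moved injectively into a sparse set. If $Q$ is amenable, we quasi-tile it and fill each tile canonically, so that only data on a set of small density need be stored. These data are sent to large bins at random. Nearby sites use the same random number, so the random choices themselves take little room.

\medskip

For $N=\{1\}$, Theorem \ref{sparse} says that $Z$ contains a factor of a subshift with $K$-separated supports. Our main result is the following.

\begin{theorem}\label{main}
Every countably infinite group $G$ has a nonempty, free, minimal subshift $X$ with the following property: for all $x,y\in X$, either $x=ky$ for some $k\in\FC(G)$, or the orbit of $(x,y)$ is dense in $X\times X$.
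\end{theorem}

{\em Sketch of proof:} We build a sequence of frames and embed the subshift of each in the subshift of the one before. Under the embedding, each marker is displayed by copies of the cluster $B$, and the remaining space is packed with copies of $P$. If the images of two points do not form a full pair, then no copy of $B$ in one faces a copy of $P$ in the other. By Lemma \ref{generic}, the two points then have the same labelled markers, up to moving each marker by an element of a finite subset of $\FC(G)$. The labels, which come from Theorem \ref{sparse}, force these displacements to agree.

\medskip

The exception in Theorem \ref{main} is present in every infinite flow. If $k\in\FC(G)$, the orbit of $(ky,y)$ lies in the union of the graphs of the finitely many conjugates of $k$, and this is a proper closed set. Together with the theorem, this observation gives the following.

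\begin{corollary}\label{strong}
A countably infinite group has a free strongly doubly minimal flow if and only if all of its elements with finite conjugacy class are central. It has a free flow in which every pair of distinct points has a dense orbit if and only if it is ICC.
\end{corollary}

\begin{corollary}\label{endo}
For $X$ as in Theorem \ref{main}, every continuous equivariant map $f:X\to X$ is translation by a central element of $G$.
\end{corollary}
\begin{proof}
The graph of $f$ is a proper minimal subset of $X\times X$. Hence there is a finite conjugacy class $\mathcal K$ such that $f(x)=k(x)x$, with $k(x)\in\mathcal K$, for all $x$. By freeness, $k:X\to\mathcal K$ is well defined, continuous and equivariant. Since $X$ is infinite and minimal it is uncountable, so $X\times X$ has a dense orbit. Then $G$ acts transitively on $\mathcal K\times\mathcal K$, and $\mathcal K$ is a single element.
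\end{proof}

By King's theorem \cite{K}, pairs cannot be replaced by quadruples in Theorem \ref{main}. We do not decide here whether they can be replaced by triples.

\section{Proofs of the main theorems}\label{proofs}

\noindent{\em Proof of Theorem \ref{sparse}.} If $Q$ is finite, take the orbit of any triple in which $\beta$ is nonzero at exactly one point. Assume from now on that $Q$ is infinite. Let $S$ be a window that generates $H$ and such that $Z$ is defined by its $S$-patterns. Bars denote images in $Q$.

Let $z\in Z$ and let $\zeta$ be a gauge. Each coset $q\in Q$ contains a unique $h_q$ with $\zeta(h_q)=1$. Put $\tau(q,q'):=h_{q'}h_q^{-1}$, and define the {\em record} at $q$ by
$$\rec(q):=\bigl((z(nh_q))_{n\in N},\,(\tau(q,\bar sq))_{s\in S}\bigr).$$
There are finitely many possible records, and $\rec$ depends continuously and equivariantly on $(z,\zeta)$. Suppose that $(z',\zeta')$ has the same records, and write $h'_q=h_qk_q$ with $k_q\in N$. Equality of the transitions $\tau(q,\bar sq)$ gives $k_{\bar sq}=k_q$, so $k_q$ is a constant $k$. It follows that $(z,\zeta)=k(z',\zeta')$. It therefore suffices to find one triple that satisfies (1) and for which $\rec$ is obtained from $\beta$ by a local rule. The orbit closure of that triple is the desired subshift.

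We first describe a way to write long labels. For an integer $b$, choose a $K$-separated set $A\subset Q$ with $1\in A$ and $|A|=b+1$. Let $D:=A^{-1}KA$, so that $|D|\le|K|(b+1)^2$, and let $M$ be a maximal $D$-separated set. The sets $Am$, $m\in M$, are disjoint and their union is $K$-separated. We store a label of $b$ bits at $m$ by writing $*$ at $m$ and the bits at the other points of $Am$. Both $M$ and the labels can be read back by a local rule.

Suppose that $Q$ is not amenable. Choose a window $T$ with $|TF|\ge2|F|$ for all finite $F$, and let $j$ be least with $2^j\ge|D|$. For finite $F$ we have $T^jF\subset D(M\cap DT^jF)$, and so $|M\cap DT^jF|\ge|F|$. By Hall's theorem there is an injection $\iota:Q\to M$ with $\iota(q)\in DT^jq$. Give $\iota(q)$ the label $(\iota(q)q^{-1},\rec(q))$, and give all other points of $M$ one further label. The number of labels is polynomial in $b$, so $b$ bits suffice when $b$ is large. This finishes the non-amenable case.

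Now suppose that $Q$ is amenable. Let $\lambda\geq1$ be a number of bits sufficient to store a record together with an element of $N$. Put $\delta:=1/(2|K|)$ and $\eta:=\delta/(6\lambda)$.

\smallskip
\noindent{\em Tiles.} For a finite set $T\ni1$, let $T^\circ:=\{t\in T:\bar S^2t\subset T\}\setminus\{1\}$. Apply the quasi-tiling theorem to the free flow $\prod_r\Col(D_r)$, where the windows $D_r$, $r\geq1$, exhaust $Q$. A point $\xi$ of this flow determines disjoint {\em tiles} $T_jq$, one for each $q$ with $q\xi\in O_j$. Let $U$ be the complement of the union of the sets $T_j^\circ q$. If the shapes are sufficiently invariant, and hence also large, then the clopen set $\{\xi:1\in U\}$ has measure less than $\eta/2$ for every invariant measure. Consequently, for all sufficiently invariant finite sets $F$,
\begin{equation}\label{seam}
|U\cap Fq|\le\eta|F|\quad\text{for all }q\text{ and all }\xi.
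\end{equation}
The tiles depend on only finitely many of the factors $\Col(D_r)$. So there is a window $D_0$ such that any $D_0$-proper coloring yields such a family of tiles by a local rule.

Let $F$ be a symmetric set, of large cardinality $n$, that satisfies (\ref{seam}) and is such that $Kv\subset F$ for at least half of all $v\in F$. Then every $K$-dense set has at least $\delta n$ points in each $Fq$. Take $b:=\lceil(\log n)^2\rceil$ in the construction above, so that $|D|=O((\log n)^4)$. Extend $AM$ to a maximal $K$-separated set $\Theta$, whose points we call {\em slots}. The support of $\beta$ will be $\Theta$. Each slot carries one of four symbols for writing labels ($*$, either bit, or `unused') and also one {\em data bit}. This makes eight nonzero symbols.

Let $o(q)$ be the first point of $M$ in $Dq$. Give the points of $M$ names so that distinct points $m,m'$ with $m'\in D(F^2\cup D_0)Dm$ have different names. The number of names needed is polynomial in $n$. The coloring that assigns to $q$ the element $o(q)q^{-1}$ and the name of $o(q)$ is $(F^2\cup D_0)$-proper. We use it to fix the tiles and the set $U$.

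\smallskip
\noindent{\em Bins.} Let $s:=\lfloor\delta n/2\rfloor$. Go through the colors in order. When the turn of $q$ comes, if $Fq$ contains at least $s$ slots that are not yet in a bin, let the first $s$ of them form a new {\em bin}, opened by $q$. Sites of the same color have disjoint sets $Fq$, so this is a local rule. At the end, every $Fq$ contains at least $s$ slots that belong to bins. Call the first $s$ of them $v_1(q),\ldots,v_s(q)$.

Choose $\sigma(m)\in\{1,\ldots,s\}$, for $m\in M$, independently and uniformly. Send each $u\in U$ to the bin that contains $v_{\sigma(o(u))}(u)$. The number of sites sent to a given bin $\Delta$ is a sum of independent random variables, indexed by $M$, with values in $[0,|D|]$. By (\ref{seam}) and the symmetry of $F$, its mean is at most
$$\sum_{v\in\Delta}\frac{|U\cap Fv|}{s}\le\eta n.$$
By Chernoff's inequality, it exceeds $2\eta n$ with probability at most $\exp(-\eta n/(3|D|))$. If $\Delta$ was opened by $q$, this event depends only on the $\sigma(m)$ with $m\in DF^2q$. So it shares variables with at most $n^4|D|^2$ other such events. For large $n$, the Local Lemma gives a choice of $\sigma$ for which every bin receives at most $2\eta n\le s/\lambda$ sites.

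Let the label of $m$ consist of its name and $\sigma(m)$. This takes $O(\log n)$ bits, which is at most $b$ for large $n$. In each bin, order the slots and the sites received by their positions relative to the site that opened the bin, and give each site received $\lambda$ slots of its own. The tiles, the set $U$, and this allocation are all obtained by local rules from $\Theta$ and the labels.

\smallskip
\noindent{\em Data.} For a shape $T$, let $\tilde T$ and $\tilde T^\circ$ be the preimages of $T$ and $T^\circ$ in $H$. For each pattern on $\tilde T\setminus\tilde T^\circ$ that occurs in some pair $(z,\zeta)$, fix an extension to $\tilde T$ that also occurs in some pair. Now start with any pair. For every tile $Tq$, replace the $\tilde T$-pattern that occurs at $h_q$ by the fixed extension of its restriction to $\tilde T\setminus\tilde T^\circ$. The points $h_q$ do not move, because $1\notin T^\circ$. A set $Sh$ that meets $\tilde T^\circ h_q$ lies in $\tilde Th_q$. Hence the result $(z,\zeta)$ again consists of a point of $Z$ and a gauge.

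In the data bits allocated to $u\in U$, store $\rec(u)$. If $u$ lies in a tile $Tq$, store $\tau(q,u)$ as well; given $uq^{-1}$, there are $|N|$ possibilities for it. These data determine the $(\tilde T\setminus\tilde T^\circ)$-pattern at $h_q$, and therefore the whole $\tilde T$-pattern. Since $\bar ST^\circ\subset T$, they determine the records on $T^\circ q$. Thus $\rec$ is obtained from $\beta$ by a local rule.
\hfill$\square$

\medskip

We next put Theorem \ref{sparse} in a form that tolerates errors in the positions at which the code is read.

\begin{lemma}\label{rigid}
Let $E\subset\FC(G)$ be a conjugation invariant window. There is a constant $c_E$ with the following property. Let $H\supset E$ be a finitely generated subgroup of $G$, let $K\subset H$ be a window, and let $Z$ be a nonempty SFT over $H$. Then there is a nonempty subshift $\Sigma\subset Z\times\mathcal R^H$, with $2\le|\mathcal R|\le c_E|K|^2$, such that for every window $R\subset H$ there is a window $V_1\subset H$ for which the following holds.

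Suppose that $(z,r),(z',r')\in\Sigma$, that $M\subset H$ is $K$-dense, and that $(k_m)_{m\in M}$ are elements of $E$ with $r'(mk_m)=r(m)$ for all $m\in M\cap V_1$. Then there is $k\in E$ such that $k_m=k$ for all $m\in M\cap R$ and $z=kz'$ on $R$.
\end{lemma}
\begin{proof}
The normal subgroup $N:=\langle E\rangle$ is finitely generated and its center has finite index, so it is residually finite. It therefore has a characteristic subgroup $N_1$ of finite index with $N_1\cap E^2=\{1\}$. Let $c_E:=81|N/N_1|$.

Apply Theorem \ref{sparse} twice, each time with the image of $K^2$ as the separation window. First use the group $H/N_1$, its finite normal subgroup $N/N_1$, and the one-point SFT. This gives a subshift of pairs $(\zeta,\beta_1)$. Then use $H$, the trivial subgroup, and $Z$. This gives a subshift of pairs $(z,\beta_2)$. Regard all of these as configurations on $H$, put
$$r(h):=\bigl(\zeta(h),\,(\beta_1(ah))_{a\in K},\,(\beta_2(ah))_{a\in K}\bigr),$$
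and let $\Sigma$ be the set of all resulting $(z,r)$. By separation, each of the last two entries takes at most $9|K|$ values. This gives the bound on $|\mathcal R|$.

Suppose first that $r'(mk_m)=r(m)$ for all $m\in M$. Since $\beta_1'$ is constant on cosets of $N$ and $KM=H$, we have $\beta_1=\beta_1'$. Hence $\zeta=\kappa\zeta'$ for some $\kappa\in N/N_1$. Then $\zeta'(mk_m)=\zeta(m)=\zeta'(m\kappa)$. A gauge is injective on cosets, so every $k_m$ has image $\kappa$ in $N/N_1$. Because $N_1\cap E^2=\{1\}$, the $k_m$ are all equal to one element $k$. The last entry of $r$ now gives $\beta_2=k\beta_2'$, and therefore $z=kz'$.

The local statement follows by compactness. If it failed for windows $V_1$ increasing to $H$, a limit of the counterexamples would contradict the preceding paragraph.
\end{proof}

\begin{proposition}\label{step}
Let $Y$ be the subshift of a frame and let $W$ be a window. There are a subshift $Y'$ of another frame, a code $\phi:Y'\to Y$, a finite set $E$ with $1\in E\subset\FC(G)$, and a subgroup $H\supset W\cup E$, such that:
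\begin{enumerate}
\item If $x,y\in Y'$ and $(\phi x,\phi y)$ is not $W$-full, there is $k\in E$ such that $x=ky$ on $H$ and $\phi x=k\phi y$ on $H$.
\item Let $k\in E$, and let $(p,q)$ be a pair of $W$-patterns shown by $(kz,z)$ for some $z\in Y$. Then for every $y\in Y'$ the pair $(k\phi y,\phi y)$ shows $(p,q)$ at an element of $H$.
\item If $k\in G\setminus E$, then $(k\phi y,\phi y)$ is $W$-full for some $y\in Y'$.
\item The code $\phi$ is injective, and no element of $W\setminus\{1\}$ fixes a point of $Y'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $(K_0,V_0,Z_0,\rho_0)$ be the frame of $Y$.

\smallskip
\noindent{\em The clusters.} Take $P$ and $B$ from Lemma \ref{clusters}. Let $L$ be a window containing $\hat P^{-1}\hat B$ and $\hat B^{-1}\hat B$, and let $E$ be the union of the finite conjugacy classes that meet $L$. The centralizer of $E$ is a normal subgroup of finite index, so its cosets are infinite. We can therefore choose a third cluster $I$ in which every $WE$-pattern of $Y$ is carried by a site in each of these cosets. Let $t:=|\hat P^{-1}\hat I|$.

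For an integer $b$, take $C$ from Lemma \ref{generic}, of cardinality $2b(t+3)$ and disjoint from $\hat B^{-1}\hat I$. Put
$$\Omega:=\hat BC\cup\hat I,\qquad\Gamma:=\Omega^{-1}\hat PC,\qquad K:=\Omega^{-1}\Omega\cup\Gamma\Gamma^{-1}.$$
Then $|K|=O(b^4)$, and we fix $b$ so large that $2(c_E|K|^2)^2\le2^b$. Divide $C$ into $b$ pairs of sets of size $t+3$. Choosing one set from each pair gives $2^b$ subsets $C_\ell$ of $C$ such that
\begin{equation}\label{distance}
|C_\ell|\ge t+3,\qquad |C_\ell\setminus C_{\ell'}|\ge t+3\quad\text{for }\ell\ne\ell'.
\end{equation}

\smallskip
\noindent{\em The new frame.} Let $T$ be a window such that $Z_0$ is defined by its $T$-patterns. We also require $T$ to contain $W$, $E$, $K$, $K_0$, $V_0$, $C$, $\Omega$, $\hat P$, $\hat P^{-1}\hat P$, and the footprints of all patterns used in $P$, $B$ and $I$. Let $H:=\langle T\rangle$. Apply Lemma \ref{rigid}, with $R=T^3$, to the SFT over $H$ obtained by restricting $Z_0\times\Col(T)$ to $H$. This gives $\Sigma$, $\mathcal R$ and $V_1$.

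Let $V\subset H$ be a window containing $V_1E^2\cup T^3$. Let $Z$ be the SFT over $G$ whose allowed $V$-patterns are those of $\Sigma$. It is nonempty, since we can copy a point of $\Sigma$ onto each coset $Hg$. Let $\rho$ be the projection of the alphabet onto $\mathcal R$, and let $Y'$ be the subshift of the frame $(K,V,Z,\rho)$. There are at most $2|\mathcal R|^2\le2^b$ labels, so we may assign distinct sets $C_\ell$ to distinct labels $\ell$.

\smallskip
\noindent{\em The code.} Let $x\in Y'$, and choose a relay of which $x$ is a reading. Let $m$ be a marker, with flag $j$. By Lemma \ref{rigid}, applied with all displacements equal to $1$, the $Z_0\times\Col(T)$ coordinate of track $j$ on $T^3m$ is determined by the restriction of $x$ to $Vm$. Define $(z^j(g),\chi^j(g))$ to be this coordinate of track $j$ if $g\in T^2m$ for some marker $m$ with flag $j$, and to be a fixed symbol otherwise. Let $i_0(g)$ be the flag of the first marker in $Kg$. All of these configurations are obtained from $x$ by local rules.

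If $m\in Kg$, then $Tg\subset T^2m$. So, for $j=i_0(g)$, the pair $(z^j,\chi^j)$ agrees on $Tg$ with a point of $Z_0\times\Col(T)$. It follows that $(z^0,z^1,i_0)$ is a relay for the old frame, and that it permits the insertion of any pattern of our three clusters at any site. It also follows that
$$\chi(g):=(i_0(g),\chi^{i_0(g)}(g))$$
is a $T$-proper coloring.

For each marker $m$ of $x$, with label $\ell$, place $I$ at $m$ and place $B$ at $cm$ for every $c\in C_\ell$. The sets $\hat Im$ and $\hat Bcm$ will be called {\em obstacles}. By the choice of $C$ and $K$ they are pairwise disjoint. Next use $\chi$ to select greedily a maximal family of sites $g$ for which the sets $\hat Pg$ are disjoint from each other and from the obstacles, and place $P$ at these sites. Let $\phi x$ be the reading provided by Lemma \ref{insert}.

The map $\phi$ is a code with range in $H$. If $x$ is a reading of a settled relay, then $(z^0,z^1,i_0)$ is settled, and so $\phi x\in Y$. By continuity, $\phi(Y')\subset Y$.

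\smallskip
\noindent{\em Proof of} (1). Suppose that $(\phi x,\phi y)$ is not $W$-full. Let $m$ be a marker of $x$ with label $\ell$, and let $c\in C_\ell$. We claim that $\hat Pcm$ meets an obstacle of $y$. If it did not, then by maximality $P$ would be placed in $\phi y$ at $gcm$ for some $g\in\hat P^{-1}\hat P$. As $B$ is placed in $\phi x$ at $cm$, Lemma \ref{clusters} would make the pair $W$-full.

The obstacle belongs to a marker $m'\in\Gamma m$ of $y$. There is only one such marker, since $\Gamma\Gamma^{-1}\subset K$. Let $\ell'$ be its label. The set $\hat Pcm$ meets $\hat Im'$ for at most $t$ values of $c$. Every other $c\in C_\ell$ satisfies
$$c\in LC_{\ell'}m'm^{-1}.$$
By (\ref{distance}) there are at least three such $c$, so $m'm^{-1}\in E$ by Lemma \ref{generic}. Each of these $c$ then lies in $LEC_{\ell'}$, and hence in $C_{\ell'}$ by separation. Thus $|C_\ell\setminus C_{\ell'}|\le t$, and $\ell=\ell'$. Since $E$ is conjugation invariant, we have shown that for each marker $m$ of $x$ there is $k_m\in E$ with
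$$y(mk_m)=x(m).$$

We now show that $k_{m_1}=k_{m_0}$ whenever $m_0,m_1$ are markers of $x$ with $m_1\in T^3m_0$. Replacing $(x,y)$ by $(m_0x,m_0y)$ conjugates all the displacements by $m_0$, so we may assume that $m_0=1$. Choose relays for $x$ and $y$, and let $j$ be the flag in the label $x(1)=y(k_{m_0})$. Track $j$ of $x$ agrees with a point of $\Sigma$ on $V\supset V_1$. Track $j$ of $y$ agrees with a point of $\Sigma$ on $Vk_{m_0}\supset V_1E$. The markers of $x$ in $H$ are $K$-dense in $H$, and corresponding labels are equal. So Lemma \ref{rigid} applies and gives $k_{m_1}=k_{m_0}$.

For $h\in H$ and $a\in T$, any markers $m_0\in Kh$ and $m_1\in Kah$ satisfy $m_1\in T^3m_0$. As $T$ generates $H$, the displacement $k_m$ takes a single value $k$ on the markers in $H$. Every marker of $x$ in $H$ is then a marker of $ky$ with the same label. Both marker sets are maximal $K$-separated in $H$, so $x=ky$ on $H$. Finally, $\phi x=k\phi y$ on $H$ because $\phi$ has range in $H$.

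\smallskip
\noindent{\em Proof of} (2). After translating $z$, we may assume that $z|_W=q$ and $(k'z)|_W=p$ for some conjugate $k'$ of $k$. Let $m\in H$ be a marker of $y$. By the choice of $I$, there is a site $u$ of $I$ that carries $z|_{WE}$ and for which $h:=um$ satisfies $hkh^{-1}=k'$. Then $h\in H$ and $h\phi y=z$ on $WE$. Hence $h\phi y$ restricts to $q$ on $W$, and $hk\phi y=k'h\phi y$ restricts to $p$.

\smallskip
\noindent{\em Proof of} (3). Let $e\in Y'$ satisfy (\ref{special}), and put $y:=k^{-1}e$. If $(\phi e,\phi y)$ is not $W$-full, then (1) gives $k'\in E$ with $e(1)=(k'y)(1)=e(k'k^{-1})$. This forces $k=k'\in E$.

\smallskip
\noindent{\em Proof of} (4). By (\ref{special}), $Y$ has at least two $W$-patterns. So if $\phi x=\phi y$, then (1) gives $k\in E$ such that $x=ky$ and $\phi y=k\phi y$ on $H$. Suppose that $k\ne1$, and let $e\in Y$ satisfy (\ref{special}). Then $(ke,e)$ shows a pair of distinct $W$-patterns. By (2), so does $(k\phi y,\phi y)$ at an element of $H$, which is a contradiction. Thus $x=y$ on $H$. Applying this to all translates of $(x,y)$ gives $x=y$.

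Finally, if $gx=x$, then the coloring obtained from $x$ satisfies $\chi(g)=\chi(1)$. This is impossible for $g\in W\setminus\{1\}$.
\end{proof}

\noindent{\em Proof of Theorem \ref{main}.} Let $F_0\subset F_1\subset\cdots$ be windows that exhaust $G$. Let $Y_0$ be the subshift of the frame $(\{1\},\{1\},\{0,1\}^G,\mathrm{id})$, and let $\pi_0$ be its identity map. Given $Y_n$ and an injective code $\pi_n:Y_n\to Y_0$, choose a window $W_n\supset F_n$ such that $z|_{W_n}$ determines $(\pi_nz)|_{F_n}$. Proposition \ref{step} then provides $Y_{n+1}$, $\phi_n$, $E_n$ and $H_n$. Put $\pi_{n+1}:=\pi_n\phi_n$, and let
$$X:=\bigcap_n\pi_n(Y_n).$$
This is a nonempty subshift. Each $x\in X$ has unique lifts $x_n\in Y_n$, and they satisfy $x_n=\phi_nx_{n+1}$.

An element that fixes $x$ fixes all of its lifts. So $X$ is free, by part (4) of the proposition. By part (2) with $k=1$, every $W_n$-pattern of $Y_n$ occurs in $x_n$. Hence every pattern of $X$ occurs in $x$, and $X$ is minimal.

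Suppose that the orbit of $(x,y)$ is not dense in $X\times X$. There are then $n_0$ and $F_{n_0}$-patterns $p,q$ of $X$ such that $(x,y)$ does not show $(p,q)$. For $n\ge n_0$ the pair $(x_n,y_n)$ is not $W_n$-full. By part (1) there is $k_n\in E_n$ with $x_n=k_ny_n$ on $H_n$. In particular,
\begin{equation}\label{local}
x=k_ny\quad\text{on }F_n.
\end{equation}

For $n\ge n_0$, let $G_n$ be the set of $k\in G$ such that $(k\pi_nz,\pi_nz)$ shows $(p,q)$ for some $z\in Y_n$. The set $G_{n_0}$ is cofinite. To see this, choose $W_{n_0}$-patterns of $Y_{n_0}$ that map to $p$ and $q$, and take a settled relay both of whose tracks lie in the SFT of the frame. Lemma \ref{insert} inserts the two patterns at $k$ and at $1$ whenever the translated footprints are disjoint, and this is so for all but finitely many $k$. Moreover $G_n\subset G_{n+1}$. For $k\in E_n$ this follows from part (2), and for $k\notin E_n$ it follows from part (3).

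Suppose that $k_n\in G_n$. By part (2), the pair $(k_ny_n,y_n)$ shows, at some $h\in H_n$, a pair of $W_n$-patterns that maps to $(p,q)$. Since $W_nh\subset H_n$, the pair $(x_n,y_n)$ shows the same patterns at $h$. Then $(x,y)$ shows $(p,q)$, a contradiction.

Thus all the $k_n$ lie in the finite set $G\setminus G_{n_0}$. Some $k\in\FC(G)$ therefore equals $k_n$ for infinitely many $n$, and (\ref{local}) gives $x=ky$.
\hfill$\square$

\end{document}
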